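\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\cR}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Classification of noncommutative \(L_p\)-spaces]
{Isomorphic classification of the \(L_p\)-spaces of properly infinite
von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(M\) and \(N\) be properly infinite von Neumann algebras with
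separable preduals, of any type and not necessarily hyperfinite.
Write \(M\preceq N\) if \(M\) embeds, with a faithful normal
conditional expectation, into a corner of \(N\oplus N^{\op}\).
For \(2<p<\infty\) we show that
\[
 L_p(M)\hookrightarrow L_p(N)
 \quad\Longleftrightarrow\quad M\preceq N.
\]
For \(1\leq p<2\) the same holds for complemented embeddings.
Hence, for \(1\leq p<\infty\), \(p\ne2\),
\[
 L_p(M)\simeq L_p(N)
 \quad\Longleftrightarrow\quad M\preceq N\ \text{ and }\ N\preceq M.
\]
\end{abstract}

\maketitle

\section{Introduction}

For a von Neumann algebra \(M\), let \(L_p(M)\) be its Haagerup
\(L_p\)-space.  Thus \(L_1(M)\) is the predual of \(M\), and
\(L_p(B(\ell_2))\) is the Schatten class \(\mathcal C_p\).
We write \(X\hookrightarrow Y\) for an isomorphic embedding of Banach
spaces and \(X\simeq Y\) for an isomorphism.  Apart from one bidual in
Section~\ref{sec:main-proof}, all von Neumann algebras have separable
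preduals.

By a theorem of Arazy and Lindenstrauss \cite[Theorem~6]{AL},
\(L_p(0,1)\not\hookrightarrow\mathcal C_p\) for \(p>2\).  Versions
for other symmetric norms are due to Astashkin, Huang, and Sukochev
\cite{AHS}, Huang, Sukochev, and Zanin \cite{HSZ}, and Gao and Huang
\cite{GH}.  If one keeps the norm and varies the algebra, the question
becomes what the Banach space \(L_p(M)\) remembers about \(M\).
Haagerup, Rosenthal, and Sukochev \cite{HRS} answered it for
hyperfinite semifinite algebras, and showed that the injective factors
of type \(\mathrm{III}_\lambda\), \(0<\lambda\leq1\), have isomorphic
\(L_p\)-spaces.  Haagerup and Musat \cite{HM} separated preduals of
injective factors as operator spaces.  Recently Huang and Sukochev
\cite{HS} proved that type III algebras and semifinite algebras have
non-isomorphic \(L_p\)-spaces for \(p\neq2\).  Gao, Huang, and Zhu
\cite{GHZ} then classified the \(L_p\)-spaces of hyperfinite type III
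algebras in terms of flows of weights.

We solve the problem for all properly infinite algebras.
Write \(M\prec N\) if there are a normal \(*\)-homomorphism
\(\pi:M\to N\vt B(\ell_2)\) and a normal unital completely positive
map \(\mathscr E:N\vt B(\ell_2)\to M\) with \(\mathscr E\pi=\id\).
Cutting by the support of \(\mathscr E\), one sees that this holds
exactly when \(M\) is isomorphic to the range of a faithful normal
conditional expectation on a corner of \(N\vt B(\ell_2)\).  Write
\(M\preceq N\) if \(M\prec N\oplus N^{\op}\).  For type III factors,
\(M\preceq N\) says that \(M\) or \(M^{\op}\) is isomorphic to a
subfactor of \(N\) with expectation.

\begin{theorem}\label{thm:classification}
Let \(M\) and \(N\) be properly infinite, and let \(1\leq p<\infty\),
\(p\ne2\).  Then
\[
 L_p(M)\simeq L_p(N)
 \quad\Longleftrightarrow\quad M\preceq N\ \text{ and }\ N\preceq M.
\]
\end{theorem}

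This is deduced from a one-sided statement.

\begin{theorem}\label{thm:embedding}
For \(M,N,p\) as above, the following are equivalent.
\begin{enumerate}
\item[(i)] \(L_p(M)\) is isomorphic to a complemented subspace of
\(L_p(N)\).
\item[(ii)] \(M\preceq N\).
\item[(iii)] \(L_p(M)\) is isometric to a \(1\)-complemented subspace
of \(L_p(N)\).
\end{enumerate}
If \(p>2\), they are also equivalent to \(L_p(M)\hookrightarrow L_p(N)\).
\end{theorem}

For \(p>2\), the main step is valid for arbitrary algebras.

\begin{theorem}\label{thm:cb}
Let \(2<p<\infty\).  If \(L_p(M)\) embeds completely isomorphically
into \(L_p(N)\), then \(M\prec N\).
\end{theorem}

Conclusions of this kind were known for surjective isometries
(Sherman \cite{Sherman}) and for \(2\)-isometric embeddings (Junge,
Ruan, and Sherman \cite{JRS}).  Here the distortion is arbitrary.
We do not settle the case of uncomplemented embeddings for \(p<2\),
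and a finite algebra enters the first two theorems only after
tensoring with \(B(\ell_2)\).

It follows that the classification does not depend on \(p\ne2\), and
that \(L_p(M)\) detects whether a properly infinite algebra \(M\) is
injective.  In particular, the \(L_p\)-space of a type III free
Araki--Woods factor \cite{Shl} is not isomorphic to that of an
injective type III factor.  The theorem also separates non-injective
factors of type \(\mathrm{III}_1\), whose flows of weights are all
trivial.  Indeed, an almost periodic free Araki--Woods factor of this
type has a faithful normal state with non-injective centralizer,
while one with continuous spectral measure has none \cite{HSV}.  So
the first cannot be \(\preceq\) the second.

We study the square functions \(\sum_iT(a_ix)^*T(a_ix)\) of an
embedding \(T\), where \(\sum_ia_i^*a_i=1\).  For commutative algebras
this method goes back to \cite{JMST}.  In general there are two
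obstacles.  One cannot average over the unitary group of a
non-injective algebra, and we use martingales instead, as in the
theory of Poisson boundaries \cite{DP}.  Moreover, in type III the
underlying random walk moves the reference state.  We couple \(M\) to
a matrix algebra of size about \(L\), in the manner of the energy
reservoirs of quantum thermodynamics \cite{Aberg}.  The state then
hardly moves during \(o(L^2)\) steps, whereas \(L^\gamma\) steps with
some \(\gamma<2\) suffice for the martingale.  For \(p=1\) we rely on
an averaging theorem of Christensen and Sinclair \cite{CS}; the role
of a stationary state there was suggested by Marrakchi's paper
\cite{Marrakchi}.  The passage from bounded to completely bounded maps
is modelled on Arazy's analysis of the images of matrix units
\cite{Arazy}.

Section~\ref{sec:forms} collects the facts on positive forms that we
need.  Section~\ref{sec:estimates} contains the martingale estimate,
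and Section~\ref{sec:cb} derives Theorem~\ref{thm:cb} from it.
The other two theorems are proved in Section~\ref{sec:main-proof}.

\section{Positive forms}\label{sec:forms}

We refer to \cite{HJX,PX} for Haagerup \(L_p\)-spaces.  Fix a faithful
normal state \(\varphi\) on \(M\), with density \(d\in L_1(M)\) and
modular group \(\sigma_t=\Ad d^{\ii t}\).  An entire element \(m\)
satisfies \(d^\alpha m=\sigma_{-\ii\alpha}(m)d^\alpha\) for
\(\alpha>0\).  Weak limits of bounded sequences are taken along a
fixed free ultrafilter.

Until we reach the case \(p=1\), let \(2<p<\infty\), \(r=p/2\) and
\(\kappa=\max\{2,r\}\).  There is \(c_r>0\) such that in every
noncommutative \(L_r\)-space
\begin{equation}\label{eq:convexity}
 \Big\|\frac{f+g}2\Big\|_r^\kappa+c_r\|f-g\|_r^\kappa
 \leq\frac{\|f\|_r^\kappa+\|g\|_r^\kappa}2;
\end{equation}
see \cite{PX,RX}.  For \(1\leq s,s'<\infty\), the Mazur map
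\(h\mapsto h^{s/s'}\) from \(L_s^+\) to \(L_{s'}^+\) is uniformly
continuous on bounded sets, with a modulus independent of the algebra
\cite{Ricard}.

Rectangular matrices over \(L_p(M)\) carry the norm of
\(L_p(M\otimes\mathbb M_n)\), and linear maps act on them entrywise.
We denote by \(\|t\|_{\cb}\) the norm of a map \(t\) on all matrices.
We call \(t\) a \emph{\(K\)-embedding} if
\(\|x\|_p\leq\|t(x)\|_p\leq K\|x\|_p\) for every matrix \(x\).
A completely isomorphic embedding is a multiple of a \(K\)-embedding.

Let \(X\) be a subspace of an \(L_p\)-space.  A \emph{positive form}
is a bounded sesquilinear map \(\Phi:X\times X\to L_r(N)\),
conjugate-linear in the first variable, such that all finite matrices
\([\Phi(x_i,x_j)]\) are positive.  For matrices \(x,y\) we put
\(\Phi(x,y)_{jl}=\sum_i\Phi(x_{ij},y_{il})\).  A linear map \(t\) is a
\emph{root} of the form \(\Phi_t(x,y)=t(x)^*t(y)\).

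\begin{lemma}\label{lem:root}
Let \(N\) be properly infinite.
\begin{enumerate}
\item[(i)] Every positive form has a root \(t:X\to L_p(N)\).
\item[(ii)] Let \(t,t':X\to L_p(N)\) be bounded, and let \(q\) be the
join of the left supports of the \(t(x)\).  If \(\Phi_t-\Phi_{t'}\) is
positive, there is a unique contraction \(c\in Nq\) with
\(t'(x)=ct(x)\) for all \(x\).  If \(\Phi_t=\Phi_{t'}\), then
\(c^*c=q\).  The same holds for column-valued \(t'\), with \(c\) a
column.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let \((x_j)\) be dense in the unit ball of \(X\), and let
\(H=[2^{-i-j}\Phi(x_i,x_j)]\in L_r(N\vt B(\ell_2))^+\).  Take
isometries \(v_i\in N\) with orthogonal ranges and put
\(t(x_j)=2^j\sum_iv_i(H^{1/2})_{ij}\).  Then
\(t(x_i)^*t(x_j)=\Phi(x_i,x_j)\), so \(t\) extends by linearity and
continuity.

(ii) Let \(1/s=1/2-1/p\).  The map
\(\sum t(x_i)g_i\mapsto\sum t'(x_i)g_i\), \(g_i\in L_s(N)\), extends
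to a contraction on \(qL_2(N)\) commuting with the right action of
\(N\).  It is therefore a left multiplication.  It is isometric if the
forms agree.
\end{proof}

For a finite column \(a=(a_i)\) over \(M\) that is \emph{isometric},
that is, \(\sum a_i^*a_i=1\), and a form \(\Phi\) on \(L_p(M)\), put
\[
 \Phi^a(x,y)=\sum_i\Phi(a_ix,a_iy).
\]
These operations form a convex semigroup.  If \(\|t\|_{\cb}<\infty\),
let \(\mathscr K(t)\) be the closure of the set of all \(\Phi_t^a\)
for pointwise weak convergence.  It is compact, and by Mazur's theorem
it is also the closure for pointwise norm convergence.  Stacking the
matrices \(a_ix\) does not change \(|x|\).  Hence, for
\(\Phi\in\mathscr K(t)\), a root of \(\Phi\) satisfies every upper or
lower norm estimate that \(t\) satisfies on all matrices, or on all
columns.

Taking adjoints gives mirror versions of these facts, for the forms
\(t(x)t(y)^*\) and for \emph{coisometric} rows \(b\), that is,
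\(\sum b_lb_l^*=1\).

\begin{lemma}\label{lem:modular}
Let \(\pi:M\to B\) be a normal \(*\)-homomorphism into a von Neumann
algebra, \(0<s<\infty\) and \(h\in L_s(B)^+\).  Suppose that
\[
 h\pi(m)=\pi(\sigma_{-\ii/s}(m))h
\]
for all entire \(m\), and that \(h\pi(z)\ne0\) for every nonzero
central projection \(z\).  Then \(\mathscr E\pi=\id\) for some normal
unital completely positive map \(\mathscr E:B\to M\).
\end{lemma}

\begin{proof}
Since \(h\) commutes with \(\pi(1)\), we may assume \(h=h\pi(1)\).
The kernel of \(h\) is invariant under \(\pi(M)\).  So the support
\(e\) of \(h\) commutes with \(\pi(M)\), and \(m\mapsto\pi(m)e\) is
injective.  For \(e_n=1_{[1/n,n]}(h)\) and entire \(m\), the function
\[
 \zeta\longmapsto e_nh^{-\zeta}\pi(\sigma_{-\ii\zeta/s}(m))h^\zeta e_n
\]
is entire, has period \(1\), and is bounded on vertical strips.  It is
thus constant, which gives
\(h^{\ii st}\pi(m)h^{-\ii st}=\pi(\sigma_t(m))e\).  So \(\pi(M)e\) is
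invariant under the modular group of the functional on \(eBe\) with
density \(h^s\).  Takesaki's theorem \cite{Takesaki} provides a normal
conditional expectation of \(eBe\) onto \(\pi(M)e\).
\end{proof}

\section{Finite-dimensional compressions and almost invariant forms}
\label{sec:estimates}

Let \(\mathscr U\) be the set of unitaries \(e^{\ii h}\) with
\(h\in M\) self-adjoint and entire.  It is \(*\)-strongly dense in the
unitary group \(U(M)\).  The next lemma comes from compressing the
crossed product \(M\rtimes_\sigma\mathbb R\) to a space of step
functions.

\begin{lemma}\label{lem:compression}
Let \(G\subset\mathscr U\) be finite and \(\delta>0\).  There is a
constant \(C\) such that, for every integer \(L\geq1\), one can find a
finite-dimensional Hilbert space \(H_L\), a density matrix
\(\omega_L\geq(CL)^{-1}\) on it, a unit vector \(\phi\in H_L\), and
unitaries \(\tilde u\in M\otimes B(H_L)\), \(u\in G\), with
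\[
 \|\tilde u(1\otimes\phi)-u\otimes\phi\|\leq\delta,\qquad
 \|[\tilde u,(d\otimes\omega_L)^{1/2}]\|_2\leq C/L.
\]
\end{lemma}

\begin{proof}
Write \(u=e^{\ii h}\), and let \(\hat h\in M\vt B(L_2(\mathbb R))\) be
multiplication by \(s\mapsto\sigma_s(h)\).  Let \(e^{\ii tP}\) be the
translation \(f(s)\mapsto f(s-t)\).  Then \(\hat h\) is fixed by
\(\sigma_t\otimes\Ad e^{\ii tP}\).

After a Fourier transform, \(P\) is multiplication by the variable
\(k\).  For an integer \(l\geq1\), let \(\phi\) be the normalized
indicator of \(-l\leq k<l\).  In the variable \(s\), the function
\(|\phi|^2\) is the Fej\'er kernel.  We can therefore fix \(l\) so
that
\[
 \|\hat h(1\otimes\phi)-h\otimes\phi\|^2
 \leq\int\|\sigma_s(h)-h\|^2|\phi(s)|^2\,ds\leq\delta^2
\]
for all \(u\in G\).  Let \(H_L\) be spanned by the indicators of the
intervals \(j/L\leq k<(j+1)/L\) contained in \([-l,l)\), and let
\(J\) be its inclusion into \(L_2(\mathbb R)\).  Let \(P_L\) act on
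the \(j\)th indicator as \(j/L\), and put
\[
 \omega_L=e^{P_L}/\tr e^{P_L}\geq e^{-2l}/(2lL),\qquad
 \tilde h=J^*\hat hJ,\qquad \tilde u=e^{\ii\tilde h}.
\]
Since \(\phi\in H_L\), we have
\(\|\tilde h(1\otimes\phi)-(1\otimes\phi)h\|\leq\delta\), and
Duhamel's formula gives the first estimate.

Next, \(e^{\ii tP}Je^{-\ii tP_L}=e^{\ii tD}J\), where \(D\) is
multiplication by \(k-\lfloor Lk\rfloor/L\).  So the modular group
\(\alpha\) of \(d\otimes\omega_L\) satisfies
\[
 \alpha_t(\tilde h)=J^*e^{-\ii tD}\hat he^{\ii tD}J,\qquad\|D\|\leq1/L.
\]
Thus \(\tilde h\) and \(\tilde u\) are entire, and
\(\|\alpha_{-\ii/2}(\tilde u)-\tilde u\|\leq C/L\).  This implies the
second estimate.
\end{proof}

The point of the following proposition is that its data do not depend
on \(t\).

\begin{proposition}\label{prop:invariant}
Let \(F\subset L_p(M)\) and \(G\subset U(M)\) be finite, and let
\(\eps>0\).  There are a matrix algebra \(A\) with an invertible
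density matrix \(\rho^p\), a unitary \(V\in M\otimes A\), and an
isometric column \(a\) over \(M\) with the following property.  For
every \(N\) and every \(t:L_p(M)\to L_p(N)\) with \(\|t\|_{\cb}\leq1\),
the form
\[
 \Psi(x,y)=\Phi_t^a\big((x\otimes\rho)V,(y\otimes\rho)V\big)
\]
satisfies \(\|\Psi(wx,wy)-\Psi(x,y)\|_r\leq\eps\) for \(x,y\in F\) and
\(w\in G\).
\end{proposition}

\begin{proof}
Put \(\xi=d^{1/p}\).  The forms \(\Psi\) are contractive and
\(\mathscr U\xi\) has dense span, so we may assume that
\(G\subset\mathscr U\) and \(F=G\xi\).  As \(r>1\), there is \(\gamma\)
with \(\kappa/r<\gamma<2\).  Apply Lemma~\ref{lem:compression} with
\(\delta=\eps/12\) and a large \(L\), and let
\(n=\lceil L^\gamma\rceil\).  Below, \(C\) denotes constants
independent of \(L\) and \(t\).

Consider the unitaries
\[
 W'=\bigoplus_{u,v,w\in G}\frac1{\sqrt2}
 \begin{pmatrix}\tilde u&\tilde v\\
 \tilde w\tilde u&-\tilde w\tilde v\end{pmatrix},
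 \qquad
 W=\begin{pmatrix}0&W'^*\\W'&0\end{pmatrix}.
\]
Then \(W=W^*\in M\otimes A_0\), where
\(A_0=B(H_L)\otimes\mathbb M_{4|G|^3}\).  Let \(\omega_0=\rho_0^p\) be
the tensor product of \(\omega_L\) and the uniform density matrix.  We
have
\begin{equation}\label{eq:W}
 \|\rho_0^{-1}\|^2\leq CL^{1/r},\qquad
 \|[W,(d\otimes\omega_0)^{1/2}]\|_2\leq C/L.
\end{equation}
Let \(W_k\) be the copy of \(W\) acting on \(M\) and on the \(k\)th
factor of a tensor power of \(A_0\), and let
\(V_k=W_k\cdots W_1\), \(V_0=1\).  Define
\[
 A=\mathbb M_n\otimes A_0^{\otimes n},\qquad
 \rho=n^{-1/p}\,1\otimes\rho_0^{\otimes n},\qquad
 V=V_0\oplus\cdots\oplus V_{n-1}.
\]
Write \(W=[W_{ij}]\) in a basis in which
\(\omega_0=\operatorname{diag}(\lambda_j)\).  The column
\(c=(\lambda_j^{1/2}W_{ij})_{i,j}\) is isometric.  Let \(a\) be a
column that implements the average of the powers \(0,\ldots,n-1\) of
the operation \(\Phi\mapsto\Phi^c\).

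We first show that the \(V_k\) almost preserve the product state.  Put
\(\eta_k=(d\otimes\omega_0^{\otimes k})^{1/2}\) and
\(\xi_k=\eta_k^{2/p}\).  Let \(\Theta\) be the compression of the
self-adjoint unitary \(\Ad W\) on \(L_2(M)\otimes L_2(A_0)\) to
\(L_2(M)\otimes\omega_0^{1/2}\).  Each copy of \(A_0\) is used only
once in \(V_k\), so
\(\langle V_k\eta_kV_k^*,\eta_k\rangle
=\langle\Theta^k\eta_0,\eta_0\rangle\).  Since \(1-x^k\leq k(1-x)\) on
\([-1,1]\), we obtain
\[
 \|V_k\eta_kV_k^*-\eta_k\|_2^2
 \leq k\|W\eta_1W-\eta_1\|_2^2\leq Cn/L^2\qquad(k\leq n).
\]
The uniform continuity of the Mazur map now gives
\begin{equation}\label{eq:drift}
 \max_{k\leq n}\|V_k\xi_k-\xi_kV_k\|_p\longrightarrow0
 \qquad(L\to\infty).
\end{equation}

Given \(t\), put \(\Phi=\Phi_t^a\), \(z_k=V_k\xi_k\), and
\(f_k=\Phi(z_k,z_k)\).  Thus \(f_k\) is in the unit ball of
\(L_r(N\otimes A_0^{\otimes k})\).  On matrices with respect to the
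last factor, the map
\begin{equation}\label{eq:E}
 Ef=\sum_j\lambda_j^{1-1/r}f_{jj}
\end{equation}
is an \(L_r\)-contraction by H\"older's inequality.  We have
\(E(f_k\otimes\rho_0^2)=f_k\).  The entries of \(z_{k+1}\) are
\(\lambda_j^{1/p}W_{ij}z_k\), so \(Ef_{k+1}=\Phi^c(z_k,z_k)\).  By the
choice of \(a\), this is within \(2/n\) of \(f_k\).  Hence
\(\|f_{k+1}+f_k\otimes\rho_0^2\|_r/2\geq\|f_k\|_r-1/n\).
By \eqref{eq:convexity}, the numbers
\(\beta_k=\|f_{k+1}-f_k\otimes\rho_0^2\|_r\) satisfy
\[
 c_r\beta_k^\kappa
 \leq\tfrac12\big(\|f_{k+1}\|_r^\kappa-\|f_k\|_r^\kappa\big)+\kappa/n .
\]
Summing over \(k\) and using \(r\leq\kappa\), we get
\begin{equation}\label{eq:increments}
 \Big(\frac1n\sum_{k<n}\beta_k^r\Big)^{1/r}\leq Cn^{-1/\kappa}.
\end{equation}

Multiplying by \(\rho_0^{-1}\) on both sides and using \eqref{eq:W}
shows that
\[
 \big\|\Phi\big(W_{k+1}(z_k\otimes1),W_{k+1}(z_k\otimes1)\big)
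 -f_k\otimes1\big\|_r\leq CL^{1/r}\beta_k .
\]
Take the diagonal block belonging to \(W'\) and to a triple
\((u,v,w)\), then its off-diagonal entry, and compress this entry by
\(\phi\).  The term \(f_k\otimes1\) disappears, and with
\(z=z_k\otimes\phi\) we obtain
\[
 \|\Phi(\tilde uz,\tilde vz)
 -\Phi(\tilde w\tilde uz,\tilde w\tilde vz)\|_r\leq CL^{1/r}\beta_k .
\]
By Lemma~\ref{lem:compression}, \(\tilde uz\) is within \(\delta\) of
\(uz_k\otimes\phi\), and \(\tilde w\tilde uz\) is within \(2\delta\) of
\(wuz_k\otimes\phi\).  Therefore
\begin{equation}\label{eq:local}
 \|\Phi(uz_k,vz_k)-\Phi(wuz_k,wvz_k)\|_r\leq CL^{1/r}\beta_k+6\delta .
\end{equation}

Finally, \(\Psi(u\xi,v\xi)\) is block diagonal, with blocks
\[
 n^{-1/r}\Phi(u\xi_kV_k,v\xi_kV_k)\otimes(\rho_0^2)^{\otimes(n-k)},
\]
and likewise for \(wu\) and \(wv\).  So \eqref{eq:drift},
\eqref{eq:increments} and \eqref{eq:local} give
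\[
 \|\Psi(wu\xi,wv\xi)-\Psi(u\xi,v\xi)\|_r
 \leq CL^{1/r-\gamma/\kappa}+\eps/2+o(1),
\]
uniformly in \(t\).  This is at most \(\eps\) for large \(L\).
\end{proof}

\begin{remark}\label{rem:mirror}
Applying the proposition to the maps \(x\mapsto t(x^*)^*\) gives its
mirror version.  There are \(A,\rho,V\) and a coisometric row \(b\)
over \(M\) such that, whenever \(\|t\|_{\cb}\leq1\), the expression
\[
 \sum_lt\big(V(xb_l\otimes\rho)\big)\,t\big(V(yb_l\otimes\rho)\big)^*
\]
changes by at most \(\eps\) when \(x,y\in F\) are replaced by
\(xw,yw\) with \(w\in G\).
\end{remark}

\section{Completely isomorphic embeddings}\label{sec:cb}

Throughout this section \(T:L_p(M)\to L_p(N)\) is a \(K\)-embedding.
Replacing \(N\) by \(N\vt B(\ell_2)\), we assume that \(N\) is
properly infinite.

Given matrix algebras \(A_k\) with invertible density matrices
\(\rho_k^p\), \(k\geq1\), let \(\cR\) be their infinite tensor product
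with respect to these states.  It is a factor.  Put
\(\cR_k=A_1\otimes\cdots\otimes A_k\) and
\(\cR_{\mathrm{alg}}=\bigcup_k\cR_k\), and write
\(\cR=\cR_k\otimes\cR_{>k}\).  Through the isometries
\(x\mapsto x\otimes\rho_{k+1}\) we regard
\[
 L_p(M)\subset L_p(M\otimes\cR_1)\subset\cdots\subset L_p(M\vt\cR),
\]
and similarly for \(N\) and for \(L_r\).  Let
\(X=\bigcup_kL_p(M\otimes\cR_k)\).  Acting entrywise, \(T\) extends to
a \(K\)-embedding of \(X\) into \(L_p(N\vt\cR)\).  The product state
induces a completely contractive \(N\)-bimodule map
\(E:L_r(N\vt\cR)\to L_r(N)\), which on each \(L_r(N\otimes\cR_k)\) has
the form \eqref{eq:E}.

\begin{lemma}\label{lem:limit}
For a suitable \(\cR\) there are a map \(t:X\to L_p(N\vt\cR)\) and
coisometric rows \(b_k\) over \(M\) such that:
\begin{enumerate}
\item[(i)] \(\|t\|_{\cb}\leq K\), and \(t(xc)=t(x)c\) for
\(c\in\cR_{\mathrm{alg}}\);
\item[(ii)] the form \(E(t(x)^*t(y))\) on \(L_p(M)\) belongs to
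\(\mathscr K(T)\);
\item[(iii)] for \(x,y\in X\) and \(w\in U(M)\),
\[
 \|t(xwb_k)t(ywb_k)^*-t(xb_k)t(yb_k)^*\|_r\longrightarrow0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a dense sequence \((x_i)\) in \(L_p(M)\) and a \(*\)-strongly dense
sequence \((w_i)\) in \(U(M)\).  Put \(\cR_0=\mathbb C\) and \(U_0=1\).
Suppose that \(U_{k-1}\in M\otimes\cR_{k-1}\) has been defined, and
let \(m_k\) be its matrix size.  Let \(F_k\) consist of the products
\(ux_i\), where \(u\) is an entry of \(U_{k-1}\) and \(i\leq k\).
Apply Remark~\ref{rem:mirror} to \(F_k\), \(\{w_1,\ldots,w_k\}\) and
\(\eps=1/(km_k^5)\).  Denote the resulting data by
\(A_k,\rho_k,V_k,b_k\), and put \(U_k=V_kU_{k-1}\).

Define a positive form on \(X\) by the weak limit
\[
 \Phi(x,y)=\lim_nT(U_nx)^*T(U_ny),
\]
and let \(t\) be a root of it.  Then \(\|t\|_{\cb}\leq K\).  Since
\(\Phi(x,yc)=\Phi(x,y)c\), we have \(|t(yc)-t(y)c|^2=0\), which proves
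(i).  Let \(x,y\in L_p(M)\), and diagonalize the density matrix of
\(\cR_n\), with eigenvalues \(\lambda_j\).  Then
\(E(T(U_nx)^*T(U_ny))=\Phi_T^a(x,y)\) for the isometric column
\(a=(\lambda_j^{1/2}(U_n)_{ij})_{i,j}\).  This proves (ii).

Fix \(k\).  The same construction, applied to the products
\(V_n\cdots V_{k+1}\), gives a positive form on \(L_p(M)\) with a root
\(t_k:L_p(M)\to L_p(N\vt\cR_{>k})\), and \(\|t_k\|_{\cb}\leq K\).
These products commute with \(\cR_k\), so
\(\Phi(x,y)=t_k(U_kx)^*t_k(U_ky)\) on \(L_p(M\otimes\cR_k)\).  By
Lemma~\ref{lem:root}, there is a contraction \(v_k\) with
\(t(x)=v_kt_k(U_kx)\) on that space.

Now let \(x=x_ic\) and \(y=x_jc'\), where \(i,j\leq k\) and \(c,c'\)
are contractions in \(\cR_{k-1}\), and let
\(w\in\{w_1,\ldots,w_k\}\).  Then \(U_kx=V_k(x'\otimes\rho_k)\), where
\(x'=U_{k-1}x\) is an \(m_k\times m_k\) matrix.  Each entry of \(x'\)
is a combination of \(m_k\) elements of \(F_k\) with coefficients of
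modulus at most one, and similarly for \(y\).  Expanding and applying
Remark~\ref{rem:mirror} to \(t_k/K\), we bound the norm in (iii) by
\(m_k^5K^2/(km_k^5)=K^2/k\).  The general case of (iii) follows by
density.
\end{proof}

Part (iii) yields a homomorphism of \(M\) into \(N\vt\cR\).  We use
part (ii) to remove the auxiliary factor \(\cR\).

\begin{lemma}\label{lem:removal}
There are a normal \(*\)-homomorphism \(\pi_0:M\to N\) and a completely
bounded map \(s_0:L_p(M)\to L_p(N\vt\cR)\) such that
\(s_0(xm)=s_0(x)\pi_0(m)\) for \(m\in M\), and
\begin{equation}\label{eq:lower}
 \|s_0(x)\|_p\geq K^{-1}\|x\|_p
\end{equation}
for every column \(x\) over \(L_p(M)\).
\end{lemma}

\begin{proof}
Let \(Q(x,y)\) be the weak limit of \(t(xb_k)t(yb_k)^*\).  By the
mirror version of Lemma~\ref{lem:root}, \(Q(x,y)=s(x)s(y)^*\) for some
\(s:X\to L_p(N\vt\cR)\), and \(\|s\|_{\cb}\leq K\).  We have
\(Q(xw,yw)=Q(x,y)\) for \(w\in U(M)\) by Lemma~\ref{lem:limit}(iii).
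The same holds for unitaries \(w\in\cR_{\mathrm{alg}}\) by part (i) of
that lemma, as they commute with the entries of \(b_k\).
Lemma~\ref{lem:root}(ii) therefore gives a \(*\)-homomorphism
\[
 \pi:M\otimes\cR_{\mathrm{alg}}\to N\vt\cR,\qquad s(xm)=s(x)\pi(m),
\]
where \(\pi(1)\) is the join of the right supports of the \(s(x)\).
Since \(s\) is weakly continuous, \(\pi\) is normal on \(M\).

Consider the space of intertwiners
\[
 \mathscr I=\{C\in N\vt\cR:\ \pi(c)C=Cc
 \text{ for all }c\in\cR_{\mathrm{alg}}\}.
\]
We have \(\pi(M)\mathscr IN\subset\mathscr I\) and
\(\mathscr I^*\mathscr I\subset\cR'\cap(N\vt\cR)=N\).  In particular,
\(\mathscr I\) contains the polar parts of its elements.  Let \((C_j)\)
be a maximal family of nonzero partial isometries in \(\mathscr I\)
with orthogonal ranges; it is countable.  Put \(Z=\sum_jC_jv_j^*\),
where the \(v_j\in N\) are isometries with orthogonal ranges.  Then
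\(Z\) is a partial isometry in \(\mathscr I\), and \(ZZ^*C=C\) for all
\(C\in\mathscr I\) by maximality.  Hence
\[
 \pi_0(m)=Z^*\pi(m)Z\in N,\qquad s_0(x)=s(x)Z
\]
have all the required properties, except possibly \eqref{eq:lower}.

Fix a column \(x\) over \(L_p(M)\).  Let \(\bar t:L_p(M)\to L_p(N)\) be
a root of the form in Lemma~\ref{lem:limit}(ii).  It is a
\(K\)-embedding.  Let \(H\) be the weak limit of the matrices
\(\bar t(xb_k)\bar t(xb_k)^*\).  By Mazur's theorem there is a net of
coisometric rows \(b\) over \(M\) along which, in norm,
\[
 \bar t(xb)\bar t(xb)^*\to H,\qquad
 t(yb)t(y'b)^*\to Q(y,y')\quad(y,y'\in X).
\]
In particular, \(\|H\|_r\geq\|x\|_p^2\).  Polar decomposition gives
contractive matrices \(J_b\) over \(N\) with
\[
 \bar t(xb)J_b=\big(\bar t(xb)\bar t(xb)^*\big)^{1/2}\longrightarrow H^{1/2}.
\]
Passing to a subnet, let \(\theta(y)\) be the weak limit of the rows
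\(t(yb)J_b\), for \(y\in X\).  By weak lower semicontinuity,
\([\theta(y_i)\theta(y_j)^*]\leq[Q(y_i,y_j)]\) for all finite families.
So \(\theta(y)=s(y)C\) for a contractive row \(C=\pi(1)C\).
As \(b\) and \(J_b\) commute with \(\cR\), we have
\(\theta(yc)=\theta(y)c\) for \(c\in\cR_{\mathrm{alg}}\).  Thus the
entries of \(C\) lie in \(\mathscr I\).  Consequently
\(\theta(x)=s_0(x)Z^*C\), and \(\|\theta(x)\|_p\leq\|s_0(x)\|_p\).

For any coisometric row \(b'\) over \(M\),
\[
 E\big(t(xb')^*\theta(x)\big)
 =\lim_b\bar t(xb')^*\bar t(xb)J_b=\bar t(xb')^*H^{1/2}.
\]
The left side has norm at most \(K\|x\|_p\|\theta(x)\|_p\).  When
\(b'\) runs through our net, the norm of the right side tends to
\(\|H\|_r\).  Hence \(\|x\|_p^2\leq K\|x\|_p\|s_0(x)\|_p\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cb}]
Apply Proposition~\ref{prop:invariant} to a multiple of \(s_0\).
Since \(s_0\) is a right module map, the form considered there is a
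multiple of
\[
 \pi_0(V)^*\big(\Phi_{s_0}^a(x,y)\otimes\rho^2\big)\pi_0(V).
\]
Neither \(V\) nor \(\rho\) affects the norms, so \(\Phi_{s_0}^a\)
itself is almost invariant on the given finite sets.  By compactness,
some \(\Phi\in\mathscr K(s_0)\) satisfies \(\Phi(wx,wy)=\Phi(x,y)\) for
all \(x,y\) and all \(w\in U(M)\).  Thus, for \(m\in M\),
\[
 \Phi(x,my)=\Phi(m^*x,y),\qquad\Phi(x,ym)=\Phi(x,y)\pi_0(m).
\]
By \eqref{eq:lower}, also \(\|\Phi(x,x)\|_r\geq K^{-2}\|x\|_p^2\).

Put \(\xi=d^{1/p}\) and \(h=\Phi(\xi,\xi)\).  For entire \(m\), let
\(m'=\sigma_{-\ii/p}(m)\) and \(m''=\sigma_{-\ii/r}(m)\).  Then
\(\xi m=m'\xi\) and \(m'^*\xi=\xi m''^*\), whence
\[
 h\pi_0(m)=\Phi(\xi,m'\xi)=\Phi(\xi m''^*,\xi)=\pi_0(m'')h .
\]
For a nonzero central projection \(z\) we have
\(\pi_0(z)h\pi_0(z)=\Phi(\xi z,\xi z)\ne0\).
Lemma~\ref{lem:modular} gives \(\mathscr E:N\vt\cR\to M\) with
\(\mathscr E\pi_0=\id\).  As \(\pi_0(M)\subset N\), restricting
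\(\mathscr E\) to \(N\) shows that \(M\prec N\).
\end{proof}

\section{Proof of the classification}\label{sec:main-proof}

From now on \(M\) and \(N\) are properly infinite, so that \(M\) is
isomorphic to \(\mathcal M=M\vt B(\ell_2)\).

\begin{lemma}\label{lem:complete}
Let \(2<p<\infty\).  If \(L_p(M)\hookrightarrow L_p(N)\), then
\(L_p(M)\) embeds completely isomorphically into
\(L_p(N\oplus N^{\op})\).
\end{lemma}

\begin{proof}
Let \(T:L_p(\mathcal M)\to L_p(N)\) be an isomorphic embedding, and put
\(T_{ij}(x)=T(x\otimes e_{ij})\).  Lemma~\ref{lem:root}, applied on the
space of rows and then in its mirror version, gives maps
\(t_j,S:L_p(M)\to L_p(N)\) with
\[
 t_j(x)^*t_{j'}(y)=\lim_iT_{ij}(x)^*T_{ij'}(y),\qquad
 S(x)S(y)^*=\lim_jt_j(x)t_j(y)^*.
\]
The same construction in \(L_p(N^{\op})=L_p(N)\) gives a map \(S'\).

If \(i_1,\ldots,i_m\) are distinct and so are \(j_1,\ldots,j_m\),
averaging over signs gives
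\(\|\sum_k|T_{i_kj_k}(x)|^2\|_r\leq\|T\|^2m^{1/r}\|x\|_p^2\).
Take the limits in the \(i_k\) and then in the \(j_k\), divide by
\(m\), and let \(m\to\infty\).  We find that, weakly,
\begin{equation}\label{eq:vanish}
 \lim_j\lim_i|T_{ij}(x)|^2=0,\quad\text{and likewise}\quad
 \lim_j\lim_i|T_{ij}(x)^*|^2=0 .
\end{equation}

Let \(x=[x_{kl}]\) be an \(n\times n\) matrix over \(L_p(M)\).  Let
\(\mu_1,\ldots,\mu_n\) be probability vectors on \(\mathbb N\) with
disjoint finite supports, let \(\nu_1,\ldots,\nu_n\) be another such
family, and put
\[
 y_{ij}=\sum_{k,l}\mu_k(i)^{1/2}\nu_l(j)^{1/2}T_{ij}(x_{kl}).
\]
For all signs, \(\sum\eps_i\eps_j'y_{ij}\) is the image under \(T\) of
an element of norm \(\|x\|_p\).  Two applications of the noncommutative
Khintchine inequality \cite{HJX,PX} show that \(\|x\|_p\) is
equivalent, with constants depending only on \(p\) and \(T\), to the
maximum of
\[
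 \|[y_{ij}]\|_p,\qquad\|[y_{ji}]\|_p,\qquad
 \Big\|\sum|y_{ij}|^2\Big\|_r^{1/2},\qquad
 \Big\|\sum|y_{ij}^*|^2\Big\|_r^{1/2}.
\]
By Mazur's theorem, we may first choose the \(\nu_l\) so that the
\(\nu_l\)-averages approximate in norm the finitely many weak limits in
\(j\) involved.  We then choose the \(\mu_k\) in the same way for the
limits in \(i\).  By \eqref{eq:vanish}, the last two quantities are
then arbitrarily small.  For
\(Y=[\sum_l\nu_l(j)^{1/2}t_j(x_{kl})]_{k,j}\), the matrix
\([y_{ij}]^*[y_{ij}]\) is close to \(Y^*Y\), and \(YY^*\) is close to
\(S(x)S(x)^*\).  So the first quantity is arbitrarily close to
\(\|S(x)\|_p\).  The second is the norm of \([y_{ij}]\) over
\(N^{\op}\), and is close to \(\|S'(x)\|_p\).  Thus \(S\oplus S'\) is a
completely isomorphic embedding.
\end{proof}

\begin{proof}[Proof of the necessity of \(M\preceq N\) for \(p>1\)]
If \(p>2\) and \(L_p(M)\hookrightarrow L_p(N)\), then \(M\preceq N\) by
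Lemma~\ref{lem:complete} and Theorem~\ref{thm:cb}.  If \(1<p<2\), a
complemented embedding gives by duality an embedding for the conjugate
exponent.
\end{proof}

We turn to \(p=1\), where we work with the adjoint maps.  Call a linear
map \(u\) between subspaces of von Neumann algebras a \emph{column map}
if there is a constant \(C\) such that, for every normal state
\(\chi\), some normal state \(\psi\) satisfies
\[
 \chi(u(x)^*u(x))\leq C\psi(x^*x)\qquad\text{for all }x.
\]
Such a map is \(\sigma\)-strongly continuous, hence normal, and has
norm at most \(C^{1/2}\) on columns of any length.  \emph{Row maps} are
defined with \(xx^*\).  A normal completely bounded map has the form
\(v^*\pi(\cdot)w\) with \(\pi\) a normal representation, so it is both
a column map and a row map.  We need two known theorems.

\begin{enumerate}
\item[(G)] If \(u\) is a normal map from a von Neumann algebra to a
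Hilbert space, there is a normal state \(\psi\) with
\(\|u(x)\|^2\leq2\|u\|^2\psi(x^*x+xx^*)\) \cite{Haagerup}.
\item[(CS)] If \(\theta:M\to M\) is completely bounded, the pointwise
weak\(^*\) closure of the maps \(x\mapsto\sum_l\theta(xb_l)b_l^*\),
with \(b\) a coisometric row, contains a right \(M\)-module map
\cite{CS}, \cite[Section~1.7]{SS}.
\end{enumerate}

In (CS), and from here on, rows and columns may be countable.  The
averages in (CS) are continuous on bounded sets of maps and fix module
maps.  By iteration and compactness, one net of rows therefore works
for all \(\theta\) at once.  The mirror statement holds for left module
maps.

\begin{lemma}\label{lem:module}
Let \(\mathscr X\) be a right \(N\)-module with an \(N\)-valued
semi-inner product.  Suppose that it is separable for the seminorm
\(\psi(\langle z,z\rangle)^{1/2}\), for some faithful normal state
\(\psi\).  Then there is a module map \(\iota:\mathscr X\to N\) with
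\(\iota(z)^*\iota(z')=\langle z,z'\rangle\).  Let \(qN\) be the
weak\(^*\) closure of its range.  Every column map \(u\) on
\(\iota(\mathscr X)\) extends to a column map on \(N\) with
\(u(z)=u(qz)\), without increasing the norm at any matrix level.
\end{lemma}

\begin{proof}
The completion of \(\mathscr X\otimes_NL_2(N)\) is a separable normal
right module.  It embeds into \(L_2(N)\) because \(N\) is properly
infinite.  The module map \(\eta\mapsto z\otimes\eta\) is then left
multiplication by an element \(\iota(z)\).  The right ideal
\(\iota(\mathscr X)\) contains positive contractions \(q_\alpha\)
tending strongly to \(q\), and we put \(u(z)=\lim u(q_\alpha z)\).
\end{proof}

The separability assumption holds whenever \(\mathscr X\) is generated
by the range of a map which satisfies the inequality defining column
maps, since bounded subsets of our algebras are strongly separable.

\begin{lemma}\label{lem:complete-one}
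If \(L_1(M)\) is isomorphic to a complemented subspace of \(L_1(N)\),
then the identity of \(M\) factors through \(N\oplus N^{\op}\) by
normal completely bounded maps.
\end{lemma}

\begin{proof}
There are normal maps \(S:\mathcal M\to N\) and \(R:N\to\mathcal M\)
with \(RS=\id\).  Let \(X=e_{11}\mathcal M\) be the space of rows, and
let \(\mathcal A=\ell_\infty(N)^{**}\).  Let
\(\mathbf E:\mathcal A\to N\) and \(\mathbf R:\mathcal A\to X\) be the
normal extensions of
\[
 (n_i)\mapsto\lim_in_i,\qquad(n_i)\mapsto\lim_ie_{1i}R(n_i).
\]
The support \(e\) of \(\mathbf E\) commutes with the constant
sequences.  For \(x\in X\) put \(\mathbf S(x)=(S(e_{i1}x))_i\), so that
\(\mathbf R\mathbf S=\id\).  By (G),
\begin{align}
 \chi\mathbf E\big(\mathbf S(x)^*\mathbf S(x)+\mathbf S(x)\mathbf S(x)^*\big)
 &\leq C\psi(x^*x),\label{eq:S}\\
 \chi\big(\mathbf R(z)^*\mathbf R(z)\big)
 &\leq C\psi\mathbf E(z^*z+zz^*).\label{eq:R}
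\end{align}
In each line \(\chi\) is an arbitrary normal state and \(\psi\) is a
normal state depending on it.  In \eqref{eq:S} we used that
\(e_{i1}xx^*e_{1i}\to0\) weak\(^*\).  The inequality \eqref{eq:R}
passes from \(\ell_\infty(N)\) to \(\mathcal A\) by Kaplansky's density
theorem.  It shows that \(\mathbf R\) vanishes on
\(e^\perp\mathcal Ae^\perp\).

Apply Lemma~\ref{lem:module} to the right \(N\)-module generated by the
elements \(e^\perp\mathbf S(x)e\), with inner product
\(\mathbf E(z^*z')\).  On this module \(\mathbf E(zz^*)=0\).  So by
\eqref{eq:S} and \eqref{eq:R}, the map
\(x\mapsto\mathbf R(e^\perp\mathbf S(x)e)\) factors through \(N\) by
column maps.  In the same way,
\(x\mapsto\mathbf R(e\mathbf S(x)e^\perp)\) factors through
\(N^{\op}\).  With \(N_1=N\oplus N^{\op}\), we obtain column maps
\(S':X\to N_1\) and \(R':N_1\to X\) such that
\[
 x-R'S'(x)=\mathbf R(e\mathbf S(x)e).
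\]
Let \(y\in M\) and \(x_j=y\otimes e_{1j}\), so that \(x_j\to0\)
strongly.  Since \(\mathbf E\) is faithful on \(e\mathcal Ae\),
\eqref{eq:S} gives \(e\mathbf S(x_j)e\to0\) \(*\)-strongly.  By (G),
the same is true after applying \(\mathbf R\).  Identifying \(M\) with
\(M\otimes e_{11}\), we conclude that
\begin{equation}\label{eq:identity}
 R'S'(y\otimes e_{1j})\,e_{j1}\longrightarrow y\quad\text{weak}^*.
\end{equation}

Let \(\mathscr Y\) be the left \(N_1\)-module generated by the
sequences \(S''(y)=(S'(y\otimes e_{1j}))_j\), with inner product
\(\langle z,z'\rangle=\lim_jz_jz_j'^*\).  Its elements are bounded and
strongly null.  Put \(R''(z)=\lim_jR'(z_j)e_{j1}\).  Then
\(R''S''=\id\) by \eqref{eq:identity}.  The maps \(S'\) and \(R'\) are
bounded on columns of length \(n\), uniformly in \(n\), and we apply
(G) to them on these spaces.  The terms \(x^*x\) vanish in the limit,
because the sequences involved are strongly null.  So for columns \(y\)
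over \(M\) and \(z\) over \(\mathscr Y\),
\[
 \chi\big(\langle S''y,S''y\rangle\big)\leq C\psi(yy^*),\qquad
 \chi\big(R''(z)R''(z)^*\big)\leq C\psi\big(\langle z,z\rangle\big).
\]
Here \(\chi\) and \(\psi\) are normal states on \(n\times n\) matrices,
quantified as before, and \(C\) is independent of \(n\).  The case
\(n=1\) and the mirror version of Lemma~\ref{lem:module} turn \(S''\)
and \(R''\) into row maps \(M\to N_1\) and \(N_1\to M\).  Summing the
two inequalities over the columns of a matrix shows that these maps are
completely bounded.
\end{proof}

\begin{proof}[Proof of the necessity of \(M\preceq N\) for \(p=1\)]
By Lemma~\ref{lem:complete-one}, it suffices to show that \(M\prec N\)
whenever \(S:M\to N\) and \(R:N\to M\) are normal and completely
bounded with \(RS=\id\).

We begin with a column that preserves \(\varphi\), constructed as in
\cite{GCDK}.  Let \(M_0\) be a weak\(^*\) dense unital
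\(*\)-subalgebra of countable dimension, consisting of entire elements
and invariant under \(\sigma_{\pm\ii/4}\).  It is spanned by elements
\(c_i=\sigma_{-\ii/4}(h_i)\), \(i\geq1\), with \(h_i=h_i^*\) and
\(\sum\|c_i\|^2\leq1\).  Put \(y=1-\sum_{i\geq1}c_i^*c_i\) and
\(c_0=v^*y^{1/2}\), where \(v\) is the polar part of
\(y^{1/2}d^{1/2}\).  The column \(c=(c_i)_{i\geq0}\) is isometric, and
each \(c_id^{1/2}\) is self-adjoint.  Hence
\begin{equation}\label{eq:stationary}
 \sum_ic_idc_i^*=\sum_id^{1/2}c_i^*c_id^{1/2}=d .
\end{equation}

For isometric columns \(a\), consider the pairs
\[
 \Phi(x,y)=\sum_iS(a_ix)^*S(a_iy),\qquad
 \Gamma(x\otimes n)=\sum_ia_i^*R(S(a_ix)n).
\]
Their pointwise weak\(^*\) closure is compact and convex.  Each pair in
it satisfies \(\Gamma(x\otimes1)=x\), and makes the algebraic tensor
product \(M\otimes N\) a module with inner product
\(\langle x\otimes n,y\otimes n'\rangle=n^*\Phi(x,y)n'\).  The
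inequalities
\[
 \chi(\Phi(x,x))\leq C\psi(x^*x),\qquad
 \chi(\Gamma(z)^*\Gamma(z))\leq C\psi(\langle z,z\rangle)
\]
are inherited from \(S\) and \(R\) at all matrix levels, with \(C\) and
\(\psi\) independent of the pair.  In particular, averaging by \(c\) is
continuous on this set.  By (CS), the subset of pairs for which
\(\Gamma\) is a left \(M\)-module map is nonempty.  It is compact,
convex and invariant under \(c\), so it contains a pair with
\(\Phi^c=\Phi\).

Apply Lemma~\ref{lem:module} to this pair, and put
\(t(x)=\iota(x\otimes1)\) and \(B=qNq\).  Then \(t\) is completely
bounded, and \(\Gamma\) becomes a normal completely bounded map
\(N\to M\) with \(\Gamma t=\id\).  Since \(\Phi^c=\Phi\), the formula
\(\lambda(m)t(x)=t(mx)\) defines a unital homomorphism \(\lambda\) from
the algebra generated by the \(c_i\) into \(B\).  It satisfies
\[
 \sum_i\lambda(c_i)^*\lambda(c_i)=q,\qquad
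 \Gamma(\lambda(m)z)=m\Gamma(z).
\]
Now apply (CS) to all the maps \(x\mapsto\Gamma(zt(x))\), \(z\in B\),
and define \(P(z)=\lim_b\sum_l\Gamma(zt(b_l))b_l^*\) along the
resulting net.  Then \(P:B\to M\) is completely bounded, and
\[
 P(q)=1,\qquad P(\lambda(m)z\lambda(m'))=mP(z)m' .
\]
It is a row map, since \(\Gamma\) is one and the rows \(t(b)\) are
uniformly bounded.  Hence it is normal, and therefore a column map as
well.

We next show that \(\lambda\) preserves adjoints on the support of
\(P\).  There is a faithful normal state on \(B\), with density
\(d_B\), such that \(zd_B^{1/2}\mapsto P(z)d^{1/2}\) is a bounded
operator from \(L_2(B)\) to \(L_2(M)\).  Its adjoint \(Y\) satisfies
\(\lambda(c_i)^*Y=Yc_i^*\).  Expanding the squares, we get
\[
 \sum_i\|(Yc_i-\lambda(c_i)Y)\eta\|^2
 =\sum_i\|Yc_i\eta\|^2-\|Y\eta\|^2\qquad(\eta\in L_2(M)).
\]
Let \(c_I\) run over the products of \(n\) of the \(c_i\), and sum this
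identity over \(\eta=c_Id^{1/2}\).  The numbers
\(\sum_{|I|=n}\|Yc_Id^{1/2}\|^2\) increase with \(n\) and are bounded
by \(\|Y\|^2\).  So for each \(i\),
\[
 \sum_{|I|=n}\|(Yc_i-\lambda(c_i)Y)c_Id^{1/2}\|^2\longrightarrow0 .
\]
Take inner products with the vectors \(z\lambda(c_I)d_B^{1/2}\), whose
squared norms sum to at most \(\|z\|^2\).  This gives
\[
 \sum_{|I|=n}\varphi\Big(c_I^*\big(c_i^*P(z)-P(\lambda(c_i)^*z)\big)c_I\Big)
 \longrightarrow0 .
\]
By \eqref{eq:stationary}, the left side equals
\(\varphi(c_i^*P(z)-P(\lambda(c_i)^*z))\) for every \(n\), so this
number is zero.  Replacing \(z\) by \(z\lambda(m')\) with
\(m'\in M_0\), we conclude that
\begin{equation}\label{eq:adjoint}
 P(\lambda(m)^*z)=m^*P(z)=P(\lambda(m^*)z)\qquad(m\in M_0,\ z\in B).
\end{equation}

The set \(\{z\in B:P(zB)=0\}\) is a weak\(^*\) closed right ideal
\((q-e)B\).  By \eqref{eq:adjoint}, it is invariant under left
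multiplication by \(\lambda(m)\) and \(\lambda(m)^*\), and it contains
\(\lambda(m)^*-\lambda(m^*)\).  So \(e\) commutes with
\(\lambda(M_0)\), and \(\pi(m)=e\lambda(m)\) is a unital
\(*\)-homomorphism of \(M_0\) into \(eBe\).

For self-adjoint \(m\in M_0\), the identity
\(P(f(\pi(m))z)=f(m)P(z)\) holds for polynomials \(f\), hence for all
continuous \(f\).  If \(f(m)=0\), it forces \(f(\pi(m))=0\).  Thus
\(\pi\) is contractive.  The functionals \(\chi(P(\,\cdot\,z))\), with
\(\chi\in M_*\) and \(z\in B\), separate the points of \(eBe\), so they
span a dense subspace of its predual.  Their compositions with \(\pi\)
are normal.  Hence \(\pi\) extends to a normal \(*\)-homomorphism of
\(M\).  On \(eBe\), the map \(P\) is an \(M\)-bimodule map with
\(P(e)=1\).

Let \(g\in L_1(eBe)\) be the density of \(\varphi\circ P\).  For entire
\(m\), the identity \(\varphi(mx)=\varphi(x\sigma_{-\ii}(m))\) gives
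\(g\pi(m)=\pi(\sigma_{-\ii}(m))g\).  Taking adjoints, we see that
\(g^*\) satisfies the same relation.  Also
\(\tr(g\pi(z))=\varphi(z)\) for \(z\in M\).  So Lemma~\ref{lem:modular}
applies to \(h=g^*g\) with \(s=1/2\), and \(M\prec N\).
\end{proof}

It remains to prove the converse statements.  A faithful normal
conditional expectation induces an isometric, \(1\)-complemented
embedding of \(L_p\)-spaces \cite{HJX}, and so does the inclusion of a
corner.  Since \(L_p(N\oplus N^{\op})\) is isometric to
\(L_p(N\oplus N)\) and \(N\) is properly infinite, (ii) implies (iii)
in Theorem~\ref{thm:embedding}.  This completes the proof of that
theorem.  Finally, \(L_p(M)\) and \(\ell_p(L_p(M))\) are isomorphic to
complemented subspaces of one another, so they are isomorphic by
Pe\l czy\'nski's decomposition method.  If \(M\preceq N\) and
\(N\preceq M\), a second application of the method gives
\(L_p(M)\simeq L_p(N)\).  This proves
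Theorem~\ref{thm:classification}.

\end{document}
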